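\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\A}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bM}{\mathbf M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\oP}{o_{\mathbf P}(1)}

\title{Kingman's coalescent in fully pushed and critical stochastic fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a reaction--diffusion equation on the line with Wright--Fisher noise of variance $1/N$, started near a pushed travelling front. Birzu, Hallatschek and Korolev conjectured that the genealogy of a fully pushed front is Kingman's coalescent on the time scale $N$. We prove this in the whole fully pushed regime: the frequencies of neutral labels converge to a Wright--Fisher diffusion with an explicit rate, independent of the position of the front. We also treat the critical point that separates fully pushed from semi-pushed fronts. There the time scale is $N/\log N$, the genealogy is again Kingman's coalescent, and the position converges to a Brownian motion with an explicit negative drift.
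\end{abstract}

\section{Introduction}
\subsection{Noisy fronts and their genealogies}

This paper concerns the ancestry of a population that invades the real line. Its density $u(t,x)\in[0,1]$ solves
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+f(u)+\sqrt{\frac{u(1-u)}{N}}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise and the local population size $N$ tends to infinity. We assume that $f\in C^2([0,1])$, $f(0)=f(1)=0$ and $f'(1)<0$. We also assume that the equation without noise has a \emph{pushed} front. This means that there are a speed $c>0$ with $c^2>4f'(0)$ and a profile $U$ with $U'<0$ such that
\begin{equation}\label{wave}
U''+cU'+f(U)=0,\qquad U(-\infty)=1,\qquad \lim_{x\to\infty}e^{\mu x}U(x)=1.
\end{equation}
Here $\lambda<\mu$ are defined by $\lambda+\mu=c$ and $\lambda\mu=f'(0)$. The value $1$ of the last limit only fixes the translation of $U$.

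The long-run contribution to the front of an individual at $x$ is of order $e^{\lambda x}$ for large $x$, while the density there is of order $e^{-\mu x}$. The variance of this contribution is thus finite exactly when $\mu>2\lambda$. We study the two regimes
\[
\textbf{(F)}\ \ \mu>2\lambda\quad\text{(fully pushed)},\qquad\qquad \textbf{(C)}\ \ \mu=2\lambda\quad\text{(critical)}.
\]
Regime (F) contains all the cases with $f'(0)\le0$, in particular bistable fronts. Fronts with $\mu<2\lambda$ are called semi-pushed and are not considered here. The standard example is
\begin{equation}\label{cubic}
f(u)=u(1-u)(2u-1+c),\qquad U(x)=(1+e^x)^{-1},\qquad \mu=1,\quad\lambda=c-1,
\end{equation}
for which (F) is $0<c<3/2$ and (C) is $c=3/2$.

Birzu, Hallatschek and Korolev \cite{BHK18,BHK21} predicted that in regime (F) the position of the front is diffusive and the genealogy is Kingman's coalescent, both on the time scale $N$. The prediction on the position was recently proved by Etheridge, Forien, Hughes and Penington \cite{EFHP}. They describe the genealogy of \eqref{spde} as out of reach, and they leave the position in regime (C) open. Etheridge and Penington \cite{EP} obtained Kingman's coalescent for a lattice version of \eqref{cubic} with $c<1$, and conjectured it for all $c<3/2$.

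We determine the joint limit of the position and of the genealogy for \eqref{spde} in both regimes, on the time scale
\[
T_N=N\quad\text{in (F)},\qquad T_N=N/\log N\quad\text{in (C)}.
\]
We follow the plan used by Agathe-Nerine \cite{AN} for wandering bumps of Hawkes processes. One first shows that the system stays near a stable manifold of stationary states. One then applies It\^o's formula to an isochronal phase, that is, a function which the deterministic flow leaves unchanged. In our setting the manifold is parametrised by the position of the front together with the frequencies of neutral labels.

\paragraph{Organization of the paper.} The labelled model is defined in Section \ref{S:model}. Section \ref{S:main} contains the results, a comparison with earlier work and an outline of the proofs. Section \ref{S:wave} deals with the deterministic front. In Section \ref{S:long} we show that the solution stays near the manifold, and in Section \ref{S:fluct} we identify its motion along it.

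\subsection{Notations and definition}
\subsubsection{Notations}

We write $\la\varphi,\varphi'\ra=\int_\R\varphi\varphi'\,dx$, $\lambda^+=\max(\lambda,0)$ and $U_X=U(\cdot-X)$. For semimartingales, $\la\cdot\ra$ and $\la\cdot,\cdot\ra$ denote brackets. Constants $C,\delta>0$ do not depend on $N$ and may change from line to line. We set
\[
g(u)=f(u)/u,\qquad f_0(u)=f(u)-\lambda\mu u,\qquad \A=\partial_x^2+c\partial_x,\qquad \A_0=\A+\lambda\mu .
\]
Then $g\in C^1([0,1])$, $g(0)=\lambda\mu$ and $|f_0(u)|\le Cu^2$. A star denotes the adjoint for $\la\cdot,\cdot\ra$, so that $\A_0^*e^{\nu x}=-(\nu-\lambda)(\mu-\nu)e^{\nu x}$. \emph{From now on all densities are written in the frame moving at speed $c$.}

\subsubsection{Definition of the model}\label{S:model}

Ancestry in \eqref{spde} is recorded by neutral labels that are passed from parent to offspring \cite{HN,DF}. Let $\mathcal I$ be a finite set of labels and $p$ a probability vector on $\mathcal I$.

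\begin{deff}\label{def:sol}
A \emph{labelled solution} is a family of continuous adapted processes $u^i\ge0$, $i\in\mathcal I$, with $u:=\sum_iu^i\le1$ and $u^i(0)=p_iu(0)$, such that weakly in $x$
\begin{equation}\label{lab}
du^i=(\A u^i+g(u)u^i)\,dt+dM^i.
\end{equation}
The $M^i$ are continuous martingale measures with
\begin{equation}\label{cov}
d\la M^i(\varphi),M^{i'}(\varphi')\ra_t=N^{-1}\big\la\varphi\varphi',\,A_{t/T_N}(i,i')u^i-u^iu^{i'}\big\ra\,dt,
\end{equation}
and the matrices $A_t$ are of one of two kinds.
\begin{enumerate}
\item \emph{Fixed labels:} $A_t$ is the identity.
\item \emph{Nested labels:} we are given $d,k\ge1$ and times $0\le t_1<\dots<t_k$, and $\mathcal I=\{1,\dots,d\}^k$, $p_i=d^{-k}$. If exactly $l$ of these times are at most $t$, then $A_t(i,i')=d^{\,l-k}$ when the words $i,i'$ share their first $l$ letters, and $A_t(i,i')=0$ otherwise. When they share these letters we require $u^i=u^{i'}$ at time $tT_N$.
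\end{enumerate}
\end{deff}

In the nested scheme, every individual alive at time $t_lT_N$ appends an independent uniform letter to the word that it inherited. In both schemes $M=\sum_iM^i$ has covariance density $u(1-u)/N$, so $u$ solves \eqref{spde} in the moving frame. The covariance density of $M^i$ with $M$ is $u^i(1-u)/N$. Weak solutions are built by the usual tightness argument; see \cite{Sh}, and \cite{DF} for a labelled version. Our results hold for any sequence of them, and uniqueness is not used.

The initial condition is deterministic, vanishes on a right half-line that may depend on $N$, and satisfies
\begin{equation}\label{init}
\|u(0)-U\|_\infty\xrightarrow[N\to\infty]{}0,\qquad u(0,x)\le Ce^{-\mu x}.
\end{equation}
As $f(u)\le Cu$, all the integrals $\int_0^\infty e^{\nu x}u(t,x)\,dx$ have finite mean, locally uniformly in $t$. We may therefore use in \eqref{lab} test functions that grow exponentially at $+\infty$ and decay exponentially at $-\infty$.

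\section{Kingman's coalescent in a noisy front}\label{S:main}
\subsection{Main results}
\subsubsection{The travelling wave and its stability}

Define
\[
\psi=-\mu^{-1}e^{cx}U',\qquad h=e^{cx}U,\qquad \fa=-\la\psi,U'\ra,\qquad \fb=\la h,U\ra .
\]
By \eqref{wave}, $(\A^*+f'(U))\psi=0$ and $(\A^*+g(U))h=0$. The functions $\psi/\fa$ and $h/\fb$ measure the effect of a small perturbation on the eventual position and on the eventual label frequencies.

\begin{lem}\label{lem:tail}
The functions $\psi,h$ and their first two derivatives are $O(\min(e^{cx},e^{\lambda x}))$. As $x\to+\infty$, the functions $\psi-e^{\lambda x}$, $h-e^{\lambda x}$, $\lambda\psi-\psi'$ and $\lambda h-h'$ are $O(e^{(\lambda-\mu)x})$. Moreover $\la e^{\mu x},f_0(U)\ra=\mu-\lambda$.
\end{lem}

We use two exponents. In (F), fix $a\in(\lambda^+,\min(c,\mu)/2)$ and let $a_0=a_1=a$. In (C), let $a_0=7\lambda/8$ and $a_1=9\lambda/8$. In both cases
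\begin{equation}\label{exps}
0<a_0\le a_1,\qquad \lambda<a_1<c/2,\qquad \lambda<2a_0<\mu,\qquad 2a_1-\lambda^+\le2a_0 .
\end{equation}

\begin{prop}\label{prop:coerc}
There are $\delta>0$ and a weight $\omega$, with $\log\omega$ Lipschitz and $\omega e^{-2a_1x}$ bounded above and away from zero, such that the operators
\[
\Lc\varphi=\A\varphi+f'(U)\varphi-\la\omega U',\varphi\ra U',\qquad
\Lc^\circ\varphi=\A\varphi+g(U)\varphi-\la\omega U,\varphi\ra U
\]
satisfy $\max(\la\omega\varphi,\Lc\varphi\ra,\la\omega\varphi,\Lc^\circ\varphi\ra)\le-\delta\int\omega(\varphi^2+\varphi'^2)$.
\end{prop}

\subsubsection{Representation on the manifold}

The states $u^i=\pi^iU_X$, with $X\in\R$ and $\pi$ a probability vector, are stationary for \eqref{lab} without noise. We attach coordinates $(X,\pi)$ to a labelled solution by solving
\begin{equation}\label{ode}
\dot X=-\big\la(\omega U')(\cdot-X),u-U_X\big\ra,\qquad
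\dot\pi^i=\big\la(\omega U)(\cdot-X),u^i-\pi^iu\big\ra,
\end{equation}
with $X_0=0$ and $\pi_0=p$. Since $-C\le\dot X\le Ce^{-2a_1X}\la e^{2a_1x},u\ra$, the solution is global. Since $0\le u^i\le u$, the vector $\pi$ remains a probability vector.

\subsubsection{Long time behavior}

We assume (F) or (C), and \eqref{init}. The first result says that $X$ is the position of the front and that $\pi$ gives the label frequencies in it.

\begin{thm}\label{thm:close}
For all $T,n>0$ and $i\in\mathcal I$,
\[
\sup_{t\le TT_N}\ \sup_{|x|\le n}\big|u^i(t,X_t+x)-\pi^i_tU(x)\big|\xrightarrow[N\to\infty]{}0\quad\text{in probability.}
\]
\end{thm}

The constants of the limit are, in (F),
\begin{equation}\label{constF}
\kappa=\frac{\int U^3e^{2cx}dx}{\big(\int U^2e^{cx}dx\big)^2},\qquad \sigma^2=\frac{\la\psi^2,U(1-U)\ra}{\fa^2},\qquad v\text{ given by \eqref{driftF}},
\end{equation}
and, in (C),
\begin{equation}\label{constC}
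\kappa=\frac1{\lambda\fb^2},\qquad\sigma^2=\frac1{\lambda\fa^2},\qquad v=-\frac{\lambda\sigma^2}2 .
\end{equation}

\begin{thm}\label{thm:fluct}
The process $(X_{tT_N},\pi_{tT_N})_{t\ge0}$ converges in law, for the topology of local uniform convergence, to $(vt+\sigma B_t,\bar\pi_t)_{t\ge0}$. Here $B$ is a standard Brownian motion, and $\bar\pi$ is an independent Wright--Fisher diffusion: a continuous martingale started from $p$ with
\[
d\la\bar\pi^i,\bar\pi^{i'}\ra_t=\kappa\big(A_t(i,i')\bar\pi^i_t-\bar\pi^i_t\bar\pi^{i'}_t\big)\,dt .
\]
\end{thm}

For the genealogy, take nested labels, a time $t>t_k$ and points $x_1,\dots,x_n\in\R$. At time $tT_N$, sample one individual at each of the points $X_{tT_N}+x_1,\dots,X_{tT_N}+x_n$. That is, draw $n$ words independently, with the local probabilities $u^i/u$ (and arbitrarily if $u=0$). Let $\Pi^{N,d}_l$ be the partition of $\{1,\dots,n\}$ in which two indices are together when their words share the first $l$ letters.

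Two individuals with the same ancestor at time $t_lT_N$ share their first $l$ letters, and two others do so with probability at most $1/d$. So, in any population labelled in this way and for every $N$, the $\Pi_l^{N,d}$ are the ancestral partitions at the times $t_lT_N$, outside an event of probability at most $kn^2/d$. The next statement, in which $d$ is arbitrary, therefore identifies the genealogy.

\begin{thm}\label{thm:king}
Let $(\Pi_s)_{s\ge0}$ be Kingman's $n$-coalescent, in which each pair of blocks merges at rate $\kappa$. Then
\[
\limsup_{N\to\infty}\ d_{\rm TV}\Big(\mathrm{Law}\big((\Pi^{N,d}_l)_{l\le k}\big),\ \mathrm{Law}\big((\Pi_{t-t_l})_{l\le k}\big)\Big)\le\frac{kn^2}d .
\]
\end{thm}

\begin{remark}
For \eqref{cubic} with $c<3/2$, $\kappa=\mathrm B(2c,3-2c)/\mathrm B(c,2-c)^2$, where $\mathrm B$ is Euler's Beta function. For $c=3/2$, with $\pi=3.14\ldots$,
\[
\kappa=\frac8{\pi^2},\qquad\sigma^2=\frac{512}{25\pi^2},\qquad v=-\frac{128}{25\pi^2}.
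\]
In (C), the coalescence rate $\kappa/T_N$ is what one obtains by cutting the divergent integral in \eqref{constF} at $x=(\log N)/\lambda$. This is twice the distance at which the expected density $NU(x)$ falls to one.
\end{remark}

\subsection{Link with the literature}

The distinction between pulled and pushed fronts is due to Stokes \cite{St}. Without noise, Roques, Garnier, Hamel and Klein \cite{RGHK} showed that every label in a pushed front settles to a fixed fraction of the profile. The formula for $\kappa$ in \eqref{constF} was derived heuristically by Hallatschek and Nelson \cite{HN}, and the threshold $\mu=2\lambda$ was identified in \cite{BHK18}.

The closest rigorous result on genealogies is \cite{EP}. It concerns a spatial Moran model with a bistable reaction, where ancestral lineages are repelled from the tip of the front. Its method does not cover $1\le c<3/2$ in \eqref{cubic}. We treat that range, the endpoint $c=3/2$ and general $f$. We do so for the stochastic PDE, and make no claim about the lattice model itself.

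For a branching Brownian motion without interaction that mimics the tip of a front, the fully pushed genealogy was found by Schertzer and Tourniaire \cite{ST}, and the semi-pushed regime was studied in \cite{To,FST}. Forien, Schertzer, Talyig\'as and Tourniaire \cite{FSTT} proved convergence of neutral fractions to a Wright--Fisher diffusion for finite-dimensional systems. They point out that an infinite-dimensional version would give Kingman's coalescent for stochastic fronts. Theorem \ref{thm:fluct} provides such a version for \eqref{spde}.

In (F), the convergence of the position alone is the main theorem of \cite{EFHP}, where the initial conditions and the norm on the profile are different. We obtain it again because the joint limit needs it. As far as we know, the statements on labels are new in both regimes, and so is the statement on the position in (C). A logarithmic correction to the Kingman time scale also appears in non-spatial models whose offspring law has tail exponent two \cite{Sc}.

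Reduction to a stable manifold through the asymptotic phase goes back to Katzenberger \cite{Ka} and Funaki \cite{Fu}, and it is the basis of both \cite{AN} and \cite{EFHP}. Tracking the phase by a differential equation such as \eqref{ode} is an idea of Kr\"uger and Stannat \cite{KS}. Lemma \ref{lem:WZ} below is a statement of Wong--Zakai type \cite{WZ}.

\subsection{Strategy of proof of the long time behavior}
\subsubsection{About Theorem \ref{thm:close}}

We subtract from $u-U_X$ the response $\eta$ to the noise of the equation linearised at $u=0$. This response has an explicit kernel and does not involve $X$. The remainder solves an equation without noise, to which Proposition \ref{prop:coerc} applies. Only integrals in time of squared norms of $\eta$ are needed, and first moments of $u$ suffice to bound them. In particular we never have to locate the end of the support of $u$.

\subsubsection{About Theorem \ref{thm:fluct}}

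Pairing the deviation from the manifold with $\psi$ and $h$ gives the isochronal phases to first order. Their drift is quadratic in the deviation. In (F) this drift is of order one on the time scale $N$. We average it by a Lyapunov equation, and its average vanishes for the labels by neutrality.

In (C) the quadratic terms located near the front vanish. However, the fluctuations are now created at distances of order $\log N$ ahead of the front and reach it after a delay, and the order of their arrival matters for the labels. We handle this with the exact isochron of a reduced system, which adds to the present state the effect of everything still on its way.

\section{The travelling wave (proofs)}\label{S:wave}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Integrating $(e^{cx}U')'=-e^{cx}f(U)$ from $-\infty$ shows that $U'$ is bounded, hence so are $U''$ and $U'''$. Equation \eqref{wave} also gives
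\[
\big(e^{\mu x}(U'+\lambda U)\big)'=-e^{\mu x}f_0(U),\qquad\big(e^{\lambda x}(U'+\mu U)\big)'=-e^{\lambda x}f_0(U).
\]
At $+\infty$ we have $f_0(U)=O(e^{-2\mu x})$, so the first identity gives $U'=O(e^{-\mu x})$. The second one, integrated from $+\infty$, shows that $U'+\mu U$ and its derivative are $O(e^{-2\mu x})$. Hence $e^{\mu x}U=1+O(e^{-\mu x})$, and the bounds follow. Integrating the first identity over $\R$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coerc}]
Let $\alpha_n=c/2$ on $[-n,n]$ and $\alpha_n=a_1$ elsewhere, and let $\omega_n(x)=\exp(2\int_0^x\alpha_n)$. Let $(V,\phi)$ be $(f'(U),-U')$ or $(g(U),U)$. With $s=\omega_n^{1/2}\varphi$, an integration by parts shows that the quadratic form to be bounded equals $-\mathcal E_n(s)$, where
\[
\mathcal E_n(s)=\int s'^2+\int(c\alpha_n-\alpha_n^2-V)s^2+\la\omega_n^{1/2}\phi,s\ra^2 .
\]
We have $V(+\infty)=\lambda\mu$ and $V(-\infty)\le0$. By \eqref{exps}, there are $x_0,\delta_0>0$ such that $c\alpha_n-\alpha_n^2-V\ge\delta_0$ for $|x|\ge x_0$ and all $n$.

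Suppose that $\|s_n\|_2=1$ and $\mathcal E_n(s_n)\le1/n$ along a sequence $n\to\infty$. Then $s_n$ is bounded in $H^1$, and a subsequence converges weakly and locally uniformly to some $s$. By dominated convergence, $\omega_n^{1/2}\phi\to s_*:=e^{cx/2}\phi$ in $L^2$. The function $s_*\in H^1$ is positive and solves $s_*''=(c^2/4-V)s_*$. Lower semicontinuity gives
\[
0\ge\int s'^2+\int(c^2/4-V)s^2+\la s_*,s\ra^2=\int s_*^2\big((s/s_*)'\big)^2+\la s_*,s\ra^2,
\]
so $s=0$. But then $\liminf\mathcal E_n(s_n)\ge\delta_0$, a contradiction.

Thus, for $n$ large, $\mathcal E_n(s)\ge\|s\|_2^2/n$ for both choices of $V$. Together with $\mathcal E_n(s)\ge\|s'\|_2^2-C\|s\|_2^2$, this proves the claim with $\omega=\omega_n$.
\end{proof}

\section{Long time behavior (proofs)}\label{S:long}
\subsection{Main structure of the proof}

Set
\[
w=u-U_X,\qquad w^i=u^i-\pi^iu,\qquad \eta^i(t)=\int_0^te^{(t-s)\A_0}dM^i_s,\qquad\eta=\sum_i\eta^i,
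\]
\[
\zeta^i=\eta^i-\pi^i\eta,\qquad r=w-\eta,\qquad r^i=w^i-\zeta^i .
\]
Note that $|w|\le1$ and $|w^i|\le u$. We use the moving norms
\[
\|\varphi\|^2=\int\omega(x-X_t)\varphi^2,\qquad\|\varphi\|_1^2=\|\varphi\|^2+\|\varphi'\|^2,
\]
and the fixed weight $\omega_0=\min(e^{2a_0x},e^{2a_1x})$. Let
\[
Q=\int\omega_0w^2,\qquad D=\sum_i\int\omega_0(\eta^i)^2,\qquad\q=D+\|r\|_1^2+\sum_i\|r^i\|_1^2 .
\]
Let $\Gamma^i(t,dx)$ be the bracket measure of $M^i$. Its density is at most $N^{-1}\int_0^tu(s,x)\,ds$. In regime (C) we also set
\[
L=\frac{\log N}\lambda,\qquad\ell=L-\frac{\log L}{2\lambda},\qquad\nu=\lambda+\frac1L,\qquad\Gamma^i_+(t)=\int_\ell^\infty e^{2\nu x}\,\Gamma^i(t,dx),
\]
so that $e^{\lambda\ell}=NL^{-1/2}$ and $T_N=N/(\lambda L)$.

Fix $T,K>0$, on which constants may now depend, and a small $\varepsilon_0>0$. Let $\tau$ be the minimum of $TT_N$ and of the first time at which one of the following holds:
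\begin{equation}\label{stop}
\begin{gathered}
|X|\ge K,\qquad\int_0^\infty e^{\lambda^+x}|w|\ge1,\qquad\sup_{-N\le x\le0}|w|\ge\varepsilon_0,\qquad\|r\|\ge\varepsilon_0,\\
\max_i\|r^i\|\ge1,\qquad\int_0^tQ\,ds\ge N^{1/4},\qquad\max_i\Gamma^i_+\ge1\ \text{ (in (C) only)}.
\end{gathered}
\end{equation}
By \eqref{init} and dominated convergence, $\|r(0)\|\to0$. Also $r^i(0)=0$, and $\tau>0$ for large $N$. All estimates below are for $t\le\tau$. There,
\begin{equation}\label{basic}
Q+\dot X^2\le C(D+\|r\|^2),\qquad\int\omega_0(w^i)^2+(\dot\pi^i)^2\le C(D+\|r^i\|^2),
\end{equation}
because $\omega_0\le C\omega$ and $\int\omega^2(U^2+U'^2)/\omega_0<\infty$.

We write $\oP$ for a process whose supremum over $[0,\tau]$ tends to zero in probability. A tilde denotes the shift $\tilde w(t,x)=w(t,x+X_t)$. Let $\mathcal T$ be the space of functions with $\int(\varphi^2+\varphi'^2+\varphi''^2)/\omega_0<\infty$. Its elements satisfy $|\varphi|\le C\omega_0^{1/2}$.

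\begin{prop}\label{prop:apriori}
If $\varepsilon_0$ is small enough, the following hold.
\begin{enumerate}
\item[(a)] $\int_0^\tau\q\,dt$ is tight. In (C) it tends to zero in probability.
\item[(b)] For every $n>0$ and $\varphi\in\mathcal T$, the following processes are $\oP$:
\[
\|r\|,\quad\|r^i\|,\quad\la\varphi,\tilde w\ra,\quad\la\varphi,\tilde w^i\ra,\quad\sup_{-N\le x\le n}|w|,\quad\sup_{|x|\le n}|w^i|,\quad\int_0^\infty e^{\lambda^+x}(|w|+|w^i|).
\]
\item[(c)] $\Pp(\tau=TT_N\text{ or }|X_\tau|=K)\to1$.
\end{enumerate}
\end{prop}

Part (a) is proved in Section \ref{S:energy} and part (b) in Section \ref{S:unif}. Part (c) follows from (a), (b) and Lemma \ref{lem:first}(ii), which rule out all the conditions in \eqref{stop} but the first.

\subsection{About the first moments}

For a test function $\theta\ge0$, \eqref{lab} reads
\begin{equation}\label{test}
d\la\theta,u^i\ra=\la\A_0^*\theta,u^i\ra\,dt+\la\theta,(g(u)-g(0))u^i\ra\,dt+dM^i(\theta).
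\end{equation}
Using $u^2\le1$ for $x<0$ and $u^2\le2U_X^2+2w^2$ for $x\ge0$, we get
\begin{equation}\label{source}
|\la\theta,(g(u)-g(0))u^i\ra|\le C\la\theta,1\wedge e^{-2\mu x}\ra+CQ\sup_{x\ge0}\theta(x)e^{-2a_0x}.
\end{equation}
The operator
\[
\mathcal G\varphi(x)=\frac1{\mu-\lambda}\int\min\big(e^{\lambda(x-y)},e^{\mu(x-y)}\big)\varphi(y)\,dy
\]
satisfies $\A_0^*\mathcal G\varphi=-\varphi$. We shall also use minima of two exponentials as test functions. It is understood that they are convolved with a fixed smooth probability density of compact support. This changes them by a bounded factor and preserves any inequality $\A_0^*\theta\le-\varepsilon\theta$ with $\varepsilon\ge0$.

\begin{lem}\label{lem:first}
\begin{enumerate}
\item[(i)] For $n\ge0$,
\[
\frac1N\E\int_0^\tau\!\!\int_n^\infty e^{2a_0x}u\,dx\,dt\le C\frac{T_N}Ne^{-(\mu-2a_0)n}+CN^{-3/4}.
\]
\item[(ii)] In (C), $\Gamma^i_+(\tau)\to0$ in probability, and for $n\le\ell$,
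\[
\E\int_n^{n+1}e^{2\lambda x}\,\Gamma^i(\tau,dx)\le CL^{-1}\min(1,e^{2\lambda n}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $\theta=\mathcal G\varphi$ with $\varphi\ge0$ in \eqref{test} and sum over $i$. By \eqref{source} and \eqref{stop},
\[
\E\int_0^\tau\la\varphi,u\ra\,dt\le\la\theta,u(0)\ra+CT_N\la\theta,1\wedge e^{-2\mu x}\ra+CN^{1/4}\sup_{x\ge0}\theta(x)e^{-2a_0x}.
\]
For $\varphi=e^{2a_0x}\mathbf 1_{x>n}$ we have $\theta\le C\min(e^{2a_0x},e^{2a_0n+\mu(x-n)})$, which gives (i).

In (C), take $\varphi=\mathbf 1_{[n,n+1]}$ with $0\le n\le\ell$. The right side is then at most $CT_Ne^{-\mu n}+CN^{1/4}e^{-7\lambda n/4}$. This is at most $CT_Ne^{-\mu n}$, because $e^{\lambda n}\le N$. The second claim of (ii) follows for $n\ge0$. For $n<0$ it follows from $u\le1$.

Finally take $\theta=\min(e^{\nu x},e^{\nu\ell+\mu(x-\ell)})$, for which $\A_0^*\theta\le0$. We have
\[
\la\theta,u(0)\ra\le C\ell e^{-\lambda\ell},\qquad\la\theta,1\wedge e^{-2\mu x}\ra\le Ce^{-\lambda\ell},\qquad\theta e^{-2a_0x}\le Ce^{-3\lambda\ell/4}.
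\]
So \eqref{test} gives $0\le\la\theta,u^i(t)\ra\le CL^{-1/2}+M^i_t(\theta)$ for $t\le\tau$. A continuous local martingale that starts from $0$ and stays above $-CL^{-1/2}$ tends to zero uniformly in probability, and so does its bracket. This bracket dominates a fixed multiple of $\Gamma^i_+$.
\end{proof}

\subsection{About the noise}

Let $\mathsf p_t$ be the centred Gaussian density of variance $2t$. For every $\alpha\in\R$,
\begin{equation}\label{kernel}
e^{\alpha x}(e^{t\A_0}\delta_y)(x)=e^{\alpha y}e^{-(\alpha-\lambda)(\mu-\alpha)t}\,\mathsf p_t(x-y+(c-2\alpha)t).
\end{equation}
In (C) we write $\rho^i=e^{\lambda x}\eta^i$ and $\rho=\sum_i\rho^i$. They solve $d\rho^i=(\partial_x^2+\lambda\partial_x)\rho^i\,dt+e^{\lambda x}dM^i$.

\begin{lem}\label{lem:noise}
In (F), $\E\int_0^\tau D\,dt\le C$. In (C), $\E\int_0^\tau D\,dt\le CL^{-1/2}$, and
\begin{equation}\label{cell}
\E\int_0^\tau\!\!\int_n^{n+1}(\rho^i)^2\,dx\,dt\le CL^{-1/2}\qquad\text{for }n\le L/2.
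\end{equation}
In both regimes, $\int_{(t-1)^+}^tD\,ds=\oP$.
\end{lem}

\begin{proof}
Stopping the noise at $\tau$ and using It\^o's isometry gives, for any weight $\varphi\ge0$,
\begin{equation}\label{iso}
\E\int_0^\tau\la\varphi,(\eta^i)^2\ra\,dt\le\E\int\Big(\int_0^\infty\la\varphi,(e^{t\A_0}\delta_y)^2\ra\,dt\Big)\Gamma^i(\tau,dy).
\end{equation}

\emph{Regime (F).} For $\varphi=e^{2ax}$, the inner integral equals $Ce^{2ay}$, by \eqref{kernel} with $\alpha=a$. Lemma \ref{lem:first}(i) gives the first claim. Now split the noise into its parts on $y\le n$ and on $y>n$, and define $D_{\le n}$ and $D_{>n}$ accordingly. Then
\[
\E\int_0^\tau D_{>n}\,dt\le Ce^{-(\mu-2a)n}+CN^{-3/4}.
\]
The covariance density of the noise is at most $1/N$. So the Burkholder--Davis--Gundy inequality in $L^2(e^{2ax}dx)$ gives $\E D_{\le n}(t)^2\le C_nN^{-2}$, and hence $\E\int_0^\tau D_{\le n}^2\,dt\le C_n/N$. The integral of $D$ over any unit time interval is at most $2\int_0^\tau D_{>n}+2(\int_0^\tau D_{\le n}^2)^{1/2}$. Letting $N\to\infty$ and then $n\to\infty$ proves the last claim.

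\emph{Regime (C).} With $K_0$ the modified Bessel function,
\[
\int_0^\infty\mathsf p_t(z+\lambda t)^2\,dt=\frac1{2\pi}e^{-\lambda z}K_0(\lambda|z|)\le C|z|^{-1/2}.
\]
By \eqref{kernel} with $\alpha=\lambda$, the left side of \eqref{cell} is at most
\[
C\,\E\int(1+|y-n|)^{-1/2}e^{2\lambda y}\,\Gamma^i(\tau,dy).
\]
The part $y\le\ell$ is at most $CL^{-1/2}$ by Lemma \ref{lem:first}(ii). Since $\Gamma^i_+(\tau)\le1$, the part $y>\ell$ is at most $CL^{-1/2}$ when $n\le L/2$, and at most $C$ for all $n$. This proves \eqref{cell}. As $\omega_0e^{-2\lambda x}=e^{-\lambda|x|/4}$, summing over $n$ gives the bound on $D$, which implies the last claim.
\end{proof}

\subsection{About the remainder}\label{S:energy}

Let $\Rc=f(u)-f(U_X)-f'(U_X)w$, so that $|\Rc|\le Cw^2$. Write $\Lc_X$ and $\Lc^\circ_X$ for the operators of Proposition \ref{prop:coerc} translated by $X$. The noise cancels in $r$ and $r^i$, and \eqref{ode} gives
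\begin{align*}
\partial_tr&=\Lc_Xr+(f'(U_X)-f'(0))\eta-\la\omega U',\tilde\eta\ra U_X'+\Rc,\\
\partial_tr^i&=\Lc^\circ_Xr^i+(g(U_X)-g(0))\zeta^i-\la\omega U,\tilde\zeta^i\ra U_X+(g(u)-g(U_X))w^i-\dot\pi^ir .
\end{align*}
The function $u^i-\eta^i$ solves the linear equation generated by $\A_0$, with a source in $L^2_{\rm loc}(dt;L^2(\omega\,dx))$. Hence the usual energy identity applies to $r$ and $r^i$.

\begin{lem}\label{lem:energy}
If $\varepsilon_0$ is small enough, then on $[0,\tau]$
\[
\frac d{dt}\|r\|^2+\delta\|r\|_1^2\le C(D+e^{-a_1N}),\qquad\frac d{dt}\|r^i\|^2+\delta\|r^i\|_1^2\le C(D+\|r\|^2).
\]
\end{lem}

\begin{proof}
Pair the first equation with $\omega(\cdot-X)r$ and use Proposition \ref{prop:coerc}. The two terms linear in $\eta$ contribute at most $C\|r\|D^{1/2}$. The motion of the weight contributes at most $C|\dot X|\|r\|^2\le C\varepsilon_0\|r\|(\|r\|+D^{1/2})$.

For $x<0$ we have $|\Rc|\le C\varepsilon_0(|r|+|\eta|)+C\mathbf 1_{x<-N}$. This region contributes at most $C\varepsilon_0\|r\|^2+C\|r\|(D^{1/2}+e^{-a_1N})$.

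For $x>0$ we use $|\Rc|\le C|w|(|r|+|\eta|)$ and $\|e^{a_1x}r\|_\infty^2\le C\|r\|\|r\|_1$. First,
\[
\int_0^\infty e^{2a_1x}|w|r^2\le C\|r\|\|r\|_1\int_0^\infty(|r|+|\eta|)\le C\varepsilon_0\|r\|_1(\|r\|+D^{1/2}).
\]
Second, by the last inequality of \eqref{exps}, by $w^2\le|w|$ and by \eqref{stop},
\begin{equation}\label{trick}
\int_0^\infty e^{2a_1x}|r||w||\eta|\le C\|r\|_1\Big(\int_0^\infty e^{\lambda^+x}w^2\Big)^{1/2}\Big(\int_0^\infty e^{2a_0x}\eta^2\Big)^{1/2}\le C\|r\|_1D^{1/2}.
\end{equation}
Young's inequality gives the first claim.

In the second equation, $|(g(u)-g(U_X))w^i|\le C|w|\min(1,U_X+|w|)$. Using \eqref{trick} with $w$ in place of $\eta$, this term contributes at most $C\|r^i\|_1Q^{1/2}$. Since $\|r\|,\|r^i\|\le1$, \eqref{basic} shows that all the other terms contribute at most $C\|r^i\|(D^{1/2}+\|r\|)$. Young's inequality concludes the proof.
\end{proof}

Integrating these inequalities and using Lemma \ref{lem:noise} proves Proposition \ref{prop:apriori}(a). It also gives
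\begin{equation}\label{window}
\|r\|+\|r^i\|=\oP,\qquad\int_{(t-1)^+}^t\q\,ds=\oP .
\end{equation}

\subsection{About the critical time scale}

In this section we are in regime (C). Fix a smooth $\vartheta\ge0$ supported in $[0,1]$ with $\int\vartheta=\lambda$, and let
\[
\chi(x)=\lambda^{-1}\int\min(1,e^{\lambda(x-y)})\vartheta(y)\,dy.
\]
Then $\chi''-\lambda\chi'=-\vartheta$, $\chi=1$ on $[1,\infty)$, and $\chi$ is comparable to $\min(1,e^{\lambda x})$. Define
\[
m^i=\la\chi,\rho^i\ra,\qquad j^i=\la\vartheta,\rho^i\ra,\qquad\bM^i=M^i(\chi e^{\lambda x}),
\]
and let $m,j,\bM$ be their sums over $i$. Thus
\begin{equation}\label{flux}
dm^i=-j^i\,dt+d\bM^i,\qquad|j^i|\le CD^{1/2}.
\end{equation}
One may think of $m^i$ as the fluctuation of label $i$ that is still ahead of the front, and of $j^i$ as the rate at which it arrives. The next lemma is the source of the logarithm in $T_N$.

\begin{lem}\label{lem:occ}
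We have
\begin{align}
\frac1N\int_0^t\!\!\int_{-\infty}^\ell e^{2\lambda x}u^i\,dx\,ds&=\frac1{\lambda T_N}\int_0^t\pi^ie^{2\lambda X}ds+\oP,\label{occ}\\
\la\bM^i,\bM^{i'}\ra_t&=\frac1{\lambda T_N}\int_0^tA_{s/T_N}(i,i')\,\pi^ie^{2\lambda X}ds+\oP.\label{brC}
\end{align}
\end{lem}

\begin{proof}
Take $\theta=\mathcal G(e^{\mu x}\mathbf 1_{x\le\ell})$ in \eqref{test} and divide by $N$. Explicitly, $\theta=\lambda^{-1}(\ell-x+\lambda^{-1})e^{\mu x}$ for $x\le\ell$, and $\theta=\lambda^{-2}e^{\lambda(x+\ell)}$ for $x>\ell$. So
\[
\theta/N\le CL^{-1/2}e^{\lambda x},\qquad\theta\le C(L+|x|)e^{\mu x}.
\]
By the first bound, $N^{-1}\la\theta,u^i\ra\le CL^{-1/2}$. By the same bound and Lemma \ref{lem:first}(ii), $N^{-1}M^i(\theta)$ has a bracket of mean $O(1/L)$. Next,
\[
\big|(g(u)-g(0))u^i-\pi^if_0(U_X)\big|\le C(|w|+|w^i|)\min(1,U_X+|w|).
\]
Paired with $\theta/N$, this error is at most $C(L/N)\q^{1/2}+CL^{-1/2}\q$, whose integral over $[0,\tau]$ tends to zero in probability. Finally, dominated convergence and Lemma \ref{lem:tail} give
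\[
L^{-1}\la\theta,f_0(U_X)\ra\longrightarrow\lambda^{-1}\la e^{\mu x},f_0(U_X)\ra=e^{2\lambda X},
\]
uniformly for $|X|\le K$. As $L/N=1/(\lambda T_N)$, this proves \eqref{occ}.

For \eqref{brC} we use \eqref{cov}. The region $x>\ell$ contributes $\oP$ by Lemma \ref{lem:first}(ii). Replacing $\chi$ by $1$ on $x\le\ell$ costs $O(T_N/N)$. The term $u^iu^{i'}$ contributes at most
\[
\frac1N\int_0^\tau\!\!\int_{-\infty}^\ell e^{2\lambda x}u^2\le C\frac{T_N}N+C\frac{e^{\lambda\ell}}N\int_0^\tau Q\,dt,
\]
which tends to zero in probability. Since $A$ is piecewise constant, \eqref{occ} gives the result.
\end{proof}

\subsection{About the uniform estimates}\label{S:unif}

We finish the proof of Proposition \ref{prop:apriori}(b).

\paragraph{Step 1: test functions.} With $\Rc^i=(g(u)-g(U_X))w^i-\dot\pi^iw$, we have for $\varphi\in\mathcal T$
\begin{equation}\label{lin}
\begin{aligned}
d\la\varphi,\tilde w\ra&=\big(\la\Lc^*\varphi,\tilde w\ra+q\big)dt+d\tilde M(\varphi),& q&=\la\varphi,\tilde\Rc\ra-\dot X\la\varphi',\tilde w\ra,\\
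d\la\varphi,\tilde w^i\ra&=\big(\la\Lc^{\circ*}\varphi,\tilde w^i\ra+q^i\big)dt+(d\tilde M^i-\pi^id\tilde M)(\varphi),& q^i&=\la\varphi,\tilde\Rc^i\ra-\dot X\la\varphi',\tilde w^i\ra.
\end{aligned}
\end{equation}
Use $|\varphi|\le C\omega_0^{1/2}$ on the right half-line and the Cauchy--Schwarz inequality on the left one. This gives
\begin{equation}\label{qbound}
|q|+|q^i|\le C\q+C\q^{1/2}\sup_{-N\le x\le0}|w|+Ce^{-a_1N}.
\end{equation}
The processes $\la\varphi,\tilde w\ra$ and $\la\varphi,\tilde w^i\ra$, as well as the linear terms in their drifts, are bounded by $C\q^{1/2}$. By \eqref{window}, the integrals over a unit time interval of the absolute values of these processes and of their drifts are $\oP$.

The brackets of the martingales in \eqref{lin} grow at rate at most $CN^{-1}\la\omega_0,u\ra$. Split this integral at $x=n$ and use Lemma \ref{lem:first}(i). It follows that the brackets are tight at time $\tau$, and that their increments over unit intervals are $\oP$. By the Dambis--Dubins--Schwarz theorem, the oscillations of the martingales over unit intervals are $\oP$ as well.

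Now compare the value at time $t$ with the average over $[t-1,t]$, or with the initial value if $t\le1$. This shows that $\la\varphi,\tilde w\ra$ and $\la\varphi,\tilde w^i\ra$ are $\oP$.

\paragraph{Step 2: compact sets.} Let $\bar\eta^i(t)=\int_0^te^{(t-s)(\A-1)}dM^i_s$. The covariance density of $M^i$ is at most $1/N$. So, for every $b\ge2$, the $L^b$ norm of $\bar\eta^i(t,x)$ is at most $C_bN^{-1/2}$. The $L^b$ norm of its increments is at most $C_bN^{-1/2}(|t-t'|^{1/4}+|x-x'|^{1/2})$. Kolmogorov's criterion and a union bound over unit boxes give
\begin{equation}\label{etabar}
\sup_{t\le TN,\ |x|\le2N^2}|\bar\eta^i(t,x)|\to0\quad\text{in probability.}
\end{equation}
Moreover,
\[
u^i(t)-\bar\eta^i(t)=e^{t(\A-1)}u^i(0)+\int_0^te^{(t-s)(\A-1)}\big[(1+g(u))u^i\big]\,ds.
\]
By \eqref{init}, the right side is uniformly within $o(1)$ of a function whose Lipschitz constant in $x$ is at most $C$. Step 1 with $\varphi\in C_c^\infty$ then shows that $\sup_{|x|\le n}(|w|+|w^i|)=\oP$.

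\paragraph{Step 3: behind the front.} Since $f'(1)<0$, there are $\delta_1,\delta_2>0$ such that
\[
-f(1-z)\le F(z):=-\delta_1z+C(z-\delta_2)^+\qquad\text{on }[0,1].
\]
Fix $\varepsilon<\delta_2$, and choose $n$ with $1-U(K-n)<\varepsilon/2$. Let $z=1-u+\sum_i\bar\eta^i$. By \eqref{etabar}, Step 2 and \eqref{init}, the following holds with probability tending to one. On $[0,\tau]\times[-2N^2,-n]$ we have $z\le2$ and
\[
\partial_tz\le\A z+F(z)+\delta_1\varepsilon,
\]
and $z\le\varepsilon$ at $t=0$ and at $x=-n$. For $C_1$ large, $\varepsilon+2e^{C_1t-x-2N^2}$ is a supersolution that dominates $z$ on the parabolic boundary. By the comparison principle, $1-u\le2\varepsilon$ on $[0,\tau]\times[-N,-n]$ for large $N$. With Step 2, and as $\varepsilon$ is arbitrary, $\sup_{-N\le x\le n}|w|=\oP$ for every fixed $n$.

\paragraph{Step 4: ahead of the front.} We have $w^-\le U_X$ and $|w^i|\le U_X+|w|$. In view of Step 2, it suffices to show that $\la\varphi,w\ra$ or $\la\varphi,\tilde w\ra$ is $\oP$ for one function $\varphi\ge0$ that equals $e^{\lambda^+x}$ for large $x$ and is integrable at $-\infty$. In (F) there is such a function in $\mathcal T$, and Step 1 applies.

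In (C) take $\varphi=\chi e^{\lambda x}$. Let $\ell_1=L^{1/4}$, $\chi_1=\chi(\cdot-\ell_1)$ and $\Delta=\la\chi-\chi_1,\rho\ra$. Then
\[
\la\chi e^{\lambda x},w\ra=\Delta+\la\chi_1e^{\lambda x},u\ra+O(\|r\|)+o(1).
\]
The drift of $\Delta$ is $J=\la\vartheta(\cdot-\ell_1)-\vartheta,\rho\ra$. By \eqref{cell},
\[
\E\int_0^\tau J^2\,dt\le CL^{-1/2},\qquad\E\int_0^\tau\Delta^2\,dt\le C\ell_1^2L^{-1/2},
\]
so $\E\int_0^\tau|\Delta J|\,dt\le CL^{-1/4}$. By Lemma \ref{lem:first}(ii), the bracket of $\Delta$ has mean at most $C\ell_1/L$. It\^o's formula for $\Delta^2$, stopped when $|\Delta|=1$, now gives $\Delta=\oP$.

For the second term, let $\theta=\min(e^{\nu x},e^{\nu\ell_1+2a_0(x-\ell_1)})$. Then $\chi_1e^{\lambda x}\le C\theta$ and $\A_0^*\theta\le-\lambda\theta/(2L)$. By \eqref{test} and \eqref{source},
\[
\la\theta,u(t)\ra\le Ce^{-\lambda\ell_1/2}\Big(L+\int_0^\tau Q\,ds\Big)+\int_0^te^{-\lambda(t-s)/(2L)}\,dM_s(\theta).
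\]
The first term tends to zero in probability. Up to $\oP$, the increments of the bracket of $M(\theta)$ are at most $C(t-s)/T_N$, by \eqref{occ} and Lemma \ref{lem:first}(ii). So $M(\theta)$, stopped at $\tau$, is tight for the uniform topology on the time scale $T_N$. Since $L\ll T_N$, an integration by parts shows that the last integral is $\oP$. This completes the proof of Proposition \ref{prop:apriori}. \qed

\section{Fluctuations on the manifold (proofs)}\label{S:fluct}
\subsection{Main structure of the proof of the theorems}

\begin{prop}\label{prop:decomp}
There are continuous semimartingales $\Theta$ and $P^i$ with $\Theta-X=\oP$ and $P^i-\pi^i=\oP$, such that, up to terms $\oP$:
\begin{enumerate}
\item the finite variation part of $\Theta$ is $vt/T_N$, and that of $P^i$ is zero;
\item $\la\Theta\ra_t=\sigma^2t/T_N$, $\la\Theta,P^i\ra_t=0$, and
\[
\la P^i,P^{i'}\ra_t=\frac\kappa{T_N}\int_0^t\big(A_{s/T_N}(i,i')\pi^i-\pi^i\pi^{i'}\big)\,ds.
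\]
\end{enumerate}
\end{prop}

This is proved in Section \ref{S:F} for (F) and in Section \ref{S:C} for (C).

\begin{proof}[Proof of Theorems \ref{thm:close} and \ref{thm:fluct}]
The constants $v$ and $\sigma$ do not depend on $K$. By Proposition \ref{prop:decomp} and Doob's inequality, $\limsup_N\Pp(|X_\tau|=K)\to0$ as $K\to\infty$. By Proposition \ref{prop:apriori}(c), the same holds for $\limsup_N\Pp(\tau<TT_N)$. Since $(X,\pi)$ does not depend on $K$, Theorem \ref{thm:close} follows from Proposition \ref{prop:apriori}(b).

Now let $K$ tend to infinity with $N$, slowly enough for Proposition \ref{prop:decomp} to remain true. Then $\Pp(\tau=TT_N)\to1$. The rescaled processes $(\Theta,P)$ are tight in $C([0,T])$. Every limit point solves the martingale problem whose generator is the sum of $v\partial_X+\frac{\sigma^2}2\partial_X^2$ and of the Wright--Fisher generator. This problem is well posed on each interval where $A$ is constant, and its solution has independent components \cite[Chapters 4, 7 and 8]{EK}.
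\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:king}]
By Theorems \ref{thm:close} and \ref{thm:fluct}, the sampled words converge in law to $n$ independent draws from $\bar\pi_t$. Put $t_{k+1}=t$. On $[t_l,t_{l+1}]$, the frequencies of the prefixes of length $l$ form a standard Wright--Fisher diffusion of rate $\kappa$.

We use its moment duality with Kingman's coalescent. Independent draws of such prefixes at time $t_{l+1}$ can be produced by running the coalescent for a time $t_{l+1}-t_l$, and then drawing one prefix for each block at time $t_l$. At time $t_l$, the $d$ extensions of each prefix of length $l-1$ have equal frequencies. So the $l$-th letters of the blocks are independent and uniform.

By downward induction on $l$, the limiting words are obtained by giving an independent uniform $l$-th letter to each block of $\Pi_{t-t_l}$, for each $l$. Outside an event of probability at most $kn^2/d$, distinct blocks receive distinct letters at every level.
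\end{proof}

\subsection{About the fully pushed regime}\label{S:F}

Here $\omega_0=e^{2ax}$. Let $\mathcal H=L^2(e^{2ax}dx)$, whose dual is $\mathcal H^*=L^2(e^{-2ax}dx)$. The operators $\Lc$ and $\Lc^\circ$ are bounded perturbations of $\A_0$ on $\mathcal H$. By Proposition \ref{prop:coerc} they generate exponentially stable semigroups, and their adjoints have domain $\mathcal T$. Duhamel's formula and \eqref{kernel} give
\[
\|e^{s\Lc}\delta_y\|_{\mathcal H}\le Ce^{ay}s^{-1/4}e^{-\delta s}.
\]
Since $2a<\mu$, for every bounded bilinear form $\beta$ on $\mathcal H$ the following integral converges absolutely:
\[
\bar\beta=\int_0^\infty\!\!\int\beta(e^{s\Lc}\delta_y,e^{s\Lc}\delta_y)\,U(y)(1-U(y))\,dy\,ds .
\]

We first compute the brackets of the martingales in \eqref{lin}. For $\varphi,\varphi_1\in\mathcal T$ we have $|\varphi\varphi_1|\le Ce^{2ax}$. By Lemma \ref{lem:first}(i) on the right and $u\le1$ on the left, large $|x|$ contribute little. On compact sets, Proposition \ref{prop:apriori}(b) allows us to replace $\tilde u^i$ by $\pi^iU$. So, up to $\oP$, the brackets are obtained by integrating $N^{-1}\varphi\varphi_1$ against the densities
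\begin{equation}\label{brF}
\begin{array}{ll}
U(1-U)&\text{for }dM\text{ with itself},\\
0&\text{for }dM\text{ with }dM^i-\pi^idM,\\
(A(i,i')\pi^i-\pi^i\pi^{i'})U&\text{for }dM^i-\pi^idM\text{ with }dM^{i'}-\pi^{i'}dM.
\end{array}
\end{equation}
The zero expresses neutrality: the exact density in the second line is $w^i(1-u)$.

\begin{lem}\label{lem:avg}
Let $\beta$ be a finite sum of bounded forms of rank one on $\mathcal H$ and of forms $(\phi,\phi_1)\mapsto\int\varrho\phi\phi_1$, where $\varrho$ is continuous and $\varrho=o(e^{2ax})$ as $|x|\to\infty$. Then
\[
\int_0^t\beta(\tilde w,\tilde w)\,ds=\bar\beta\,\frac tN+\oP,\qquad\int_0^t\beta(\tilde w,\tilde w^i)\,ds=\oP .
\]
\end{lem}

\begin{proof}
\emph{Forms of rank one.} For $\varphi,\varphi_1\in\mathcal H^*$, let $\Sigma_t(\varphi,\varphi_1)=\int_0^t\la\varphi,\tilde w\ra\la\varphi_1,\tilde w\ra\,ds$. Then
\[
|\Sigma_t(\varphi,\varphi_1)|\le C\|\varphi\|_{\mathcal H^*}\|\varphi_1\|_{\mathcal H^*}\int_0^\tau\q\,ds,
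\]
and the last factor is tight.

For $\varphi,\varphi_1\in\mathcal T$, apply It\^o's formula to $\la\varphi,\tilde w\ra\la\varphi_1,\tilde w\ra$, using \eqref{lin}. Each factor is both $\oP$ and $O(\q^{1/2})$. Hence the product and the stochastic integrals are $\oP$. So are the integrals that contain $q$, by \eqref{qbound} and Proposition \ref{prop:apriori}. With \eqref{brF}, what remains is
\begin{equation}\label{lyap}
-\Sigma_t(\Lc^*\varphi,\varphi_1)-\Sigma_t(\varphi,\Lc^*\varphi_1)=\frac tN\la\varphi\varphi_1,U(1-U)\ra+\oP .
\end{equation}

Write $S_s=e^{s\Lc^*}$. In the projective tensor product of $\mathcal H^*$ with itself,
\[
\varphi\otimes\varphi_1=-\int_0^\infty\big(\Lc^*S_s\varphi\otimes S_s\varphi_1+S_s\varphi\otimes\Lc^*S_s\varphi_1\big)\,ds,
\]
and the integrand is continuous and decays exponentially. Approximate this integral by a finite Riemann sum, and apply \eqref{lyap} to each of its terms. By the bound on $\Sigma_t$, we obtain
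\[
\Sigma_t(\varphi,\varphi_1)=\frac tN\int_0^\infty\la S_s\varphi\,S_s\varphi_1,U(1-U)\ra\,ds+\oP .
\]
This is the first claim for a form of rank one, and it extends from $\mathcal T$ to $\mathcal H^*$ by density. For the pair $(\tilde w,\tilde w^i)$, use $\Lc^\circ$ in the second argument. By \eqref{brF}, the right side of \eqref{lyap} is then $\oP$, and the second claim follows in the same way.

\emph{Local forms.} Let $E_n$ replace a function by its averages on intervals of length $1/n$ inside $[-n,n]$, and by zero outside. The form $\beta_n=\beta(E_n\cdot,E_n\cdot)$ has finite rank, and $\bar\beta_n\to\bar\beta$ by dominated convergence. The region $|x|>n_1$ contributes at most $\varepsilon\q$ to $\beta$ and to $\beta_n$, where $\varepsilon\to0$ as $n_1\to\infty$.

On a compact interval, the squared $L^2$ distance between a function and its image under $E_n$ is at most a constant times an average of its squared $L^2$ increments, over shifts $|z|\le1/n$. For $r$ and $r^i$ these are at most $Cz^2\q$. For $\eta^i$, \eqref{kernel} gives
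\[
\int_0^\infty\big\|(e^{t\A_0}\delta_y)(\cdot+z)-e^{t\A_0}\delta_y\big\|_{\mathcal H}^2\,dt\le C|z|e^{2ay}.
\]
Arguing as in \eqref{iso}, we get $\E\int_0^\tau\|\eta^i(\cdot+z)-\eta^i\|_{\mathcal H}^2\,dt\le C|z|$. So the time integral of $|\beta-\beta_n|$, evaluated at $(\tilde w,\tilde w)$ or $(\tilde w,\tilde w^i)$, tends to zero in probability when $N\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decomp} in (F)]
By Lemma \ref{lem:tail}, $\psi$ and $h$ belong to $\mathcal T$. Define
\[
\Theta=X+\fa^{-1}\la\psi,\tilde w\ra,\qquad P^i=\pi^i+\fb^{-1}\la h,\tilde w^i\ra .
\]
They are within $\oP$ of $X$ and $\pi^i$. By \eqref{ode}, $\la\Lc^*\psi,\tilde w\ra=-\fa\dot X$ and $\la\Lc^{\circ*}h,\tilde w^i\ra=-\fb\dot\pi^i$. So the linear terms in \eqref{lin} cancel:
\begin{align*}
\fa\,d\Theta&=\big(\la\psi,\tilde\Rc\ra-\dot X\la\psi',\tilde w\ra\big)dt+d\tilde M(\psi),\\
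\fb\,dP^i&=\big(\la h,(g(\tilde u)-g(U))\tilde w^i\ra-\dot\pi^i\la h,\tilde w\ra-\dot X\la h',\tilde w^i\ra\big)dt+(d\tilde M^i-\pi^id\tilde M)(h).
\end{align*}
The brackets are given by \eqref{brF}, and they are those announced in \eqref{constF}.

Both $\psi$ and $h$ are $o(e^{2ax})$ at $\pm\infty$, and $w=\oP$ on compact sets. We may therefore replace $\tilde\Rc$ by $\frac12f''(U)\tilde w^2$, and $g(\tilde u)-g(U)$ by $g'(U)\tilde w$, at a total cost $\oP$. By \eqref{ode}, the drift of $P^i$ then becomes a bilinear form in $(\tilde w,\tilde w^i)$ of the type treated in Lemma \ref{lem:avg}, so its integral is $\oP$. The drift of $\Theta$ becomes $\fa^{-1}\beta(\tilde w,\tilde w)$, and Lemma \ref{lem:avg} gives
\begin{equation}\label{driftF}
v=\frac{\bar\beta}\fa,\qquad\text{where}\quad\beta(\phi,\phi_1)=\frac12\int\psi f''(U)\phi\phi_1+\la\omega U',\phi\ra\la\psi',\phi_1\ra .\qedhere
\end{equation}
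\end{proof}

\subsection{About the critical regime}\label{S:C}

We call a continuous semimartingale \emph{negligible} if its bracket and the total variation of its drift, both taken at time $\tau$, tend to zero in probability. We write $\simeq$ between two differentials whose difference is negligible. A drift of order $\q$ is negligible, by Proposition \ref{prop:apriori}(a). So is $dM^i(\varphi)$ when $\int\varphi^2\le C$, because $T_N/N\to0$.

Let $\psi_X=e^{\lambda X}\psi(\cdot-X)$ and $h_X=e^{\lambda X}h(\cdot-X)$. By Lemma \ref{lem:tail}, the four functions
\begin{equation}\label{loc}
\partial_X\psi_X,\qquad\partial_Xh_X,\qquad\psi_X-\chi e^{\lambda x},\qquad h_X-\chi e^{\lambda x}
\end{equation}
are $O(\min(e^{\mu x},e^{-\lambda x}))$. Also $\la\psi_X+h_X,|\varphi|\ra\le C\|\varphi\|$. Since $\eta^i=w^i-r^i+\pi^i(w-r)$, Proposition \ref{prop:apriori}(b) gives
\begin{equation}\label{Lambda}
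\Lambda:=\sum_i\la\chi,|\rho^i|\ra=\oP .
\end{equation}

\paragraph{Step 1: the reduced system.} Set $\gamma=\fa/(\lambda\fb)$ and
\[
R=\frac\fa\lambda e^{\lambda X},\qquad Z=R+\la\psi_X,w\ra,\qquad\hat R=Z-m,
\]
\[
W^i=\la h_X,w^i\ra-(m^i-\pi^im),\qquad\hat\pi^i=\pi^i+\gamma W^i/R .
\]
By \eqref{loc}, $\hat R-R$, $W^i$ and $\la h_X,w\ra-m$ are $O(\q^{1/2})$. By Proposition \ref{prop:apriori}(b) and \eqref{Lambda}, $Z-R$, $\hat R-R$ and $W^i$ are $\oP$. We stop all processes when one of the $\oP$ differences of this section exceeds a small constant. This has no effect outside an event of vanishing probability, and it keeps $Z$ and $\hat R$ in a compact subset of $(0,\infty)$.

We have $(\A^*+f'(U_X))\psi_X=0$ and $\la\psi_X,U_X'\ra=-\fa e^{\lambda X}$. Hence
\[
dZ=\big(\dot X\la\partial_X\psi_X,w\ra+\la\psi_X,\Rc\ra\big)dt+dM(\psi_X)\simeq d\bM,
\]
and $d\hat R\simeq j\,dt$ by \eqref{flux}.

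Similarly, $(\A^*+g(U_X))h_X=0$ and $\la h_X,U_X\ra=R/\gamma$. Hence
\[
d\la h_X,w^i\ra\simeq-\dot\pi^i\big(R/\gamma+\la h_X,w\ra\big)dt+d\bM^i-\pi^id\bM .
\]
Subtract $d(m^i-\pi^im)$ and use $\dot\pi^i(\la h_X,w\ra-m)=O(\q)$. This gives $dW^i\simeq(j^i-\pi^ij-\dot\pi^iR/\gamma)\,dt$. Since $W^i\dot R=O(\q)$, we get $d\hat\pi^i\simeq\gamma R^{-1}(j^i-\pi^ij)\,dt$. Here $R$ and $\pi^i$ can be replaced by $\hat R$ and $\hat\pi^i$, at a cost $O(\q)$. We arrive at
\begin{equation}\label{reduced}
d\hat R\simeq j\,dt,\qquad d(\hat R^\gamma\hat\pi^i)\simeq\gamma\hat R^{\gamma-1}j^i\,dt .
\end{equation}

\paragraph{Step 2: the isochron of the reduced system.} The process $\mathcal C^i$ in the next lemma is the total future increment of $\int F(\hat R)j^i\,dt$, if the noise were switched off at the present time.

\begin{lem}\label{lem:WZ}
Let $F$ be smooth and bounded, with bounded derivatives. There is a continuous semimartingale $\mathcal C^i=\oP$ such that
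\[
F(\hat R)j^i\,dt+d\mathcal C^i\simeq F(Z)\,d\bM^i+\tfrac12F'(Z)\,d\la\bM,\bM^i\ra .
\]
\end{lem}

\begin{proof}
Let $\mathsf P_s=e^{s(\partial_x^2-\lambda\partial_x)}$. We have $\partial_s\mathsf P_s\chi=-\mathsf P_s\vartheta\le0$, and $\mathsf P_s\chi\to0$ pointwise as $s\to\infty$. Therefore
\begin{equation}\label{ints}
\int_0^\infty\mathsf P_s\vartheta\,ds=\chi,\qquad\int_0^\infty(\chi-\mathsf P_s\chi)\,\mathsf P_s\vartheta\,ds=\frac{\chi^2}2 .
\end{equation}
For $t'\ge t$, define
\[
R_t^{t'}=Z_t-\la\mathsf P_{t'-t}\chi,\rho_t\ra,\qquad J_t^{t'}=\la\mathsf P_{t'-t}\vartheta,\rho^i_t\ra,\qquad\mathcal C^i_t=\int_t^\infty F(R_t^{t'})J_t^{t'}\,dt' .
\]
Then $R^t_t=\hat R_t$ and $J^t_t=j^i_t$. Moreover
\begin{equation}\label{small}
|R_t^{t'}-Z_t|\le\Lambda_t,\qquad\int_t^\infty|J_t^{t'}|\,dt'\le\Lambda_t,
\end{equation}
so $\mathcal C^i=\oP$ by \eqref{Lambda}.

Write $dZ=d\bM+dE$, where $E$ is negligible. For fixed $t'$, the differentials in $t$ are
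\[
dR^{t'}=dE+dM\big((\chi-\mathsf P_{t'-t}\chi)e^{\lambda x}\big),\qquad dJ^{t'}=dM^i\big((\mathsf P_{t'-t}\vartheta)e^{\lambda x}\big).
\]
Apply It\^o's formula to $F(R^{t'})J^{t'}$ and integrate over $t'$. The stochastic Fubini theorem applies by \eqref{ints} and \eqref{small}. We find that $F(\hat R)j^i\,dt+d\mathcal C^i$ is a sum of three kinds of terms. The brackets that appear in them are tight by Lemma \ref{lem:occ}.
\begin{itemize}
\item The terms $F'(R^{t'})J^{t'}dR^{t'}$ and $\frac12F''(R^{t'})J^{t'}d\la R^{t'}\ra$ carry a factor $O(\Lambda)$ after integration in $t'$, by \eqref{small}. They are negligible.
\item The term $F(R^{t'})\,dJ^{t'}$ gives a stochastic integral against $M^i$. By \eqref{ints} and \eqref{small}, its integrand is $(F(Z)+O(\Lambda))\chi e^{\lambda x}$. It is thus $\simeq F(Z)\,d\bM^i$.
\item In $F'(R^{t'})\,d\la R^{t'},J^{t'}\ra$, the part coming from $E$ is negligible by the Kunita--Watanabe inequality. The other part integrates $(\frac12F'(Z)+O(\Lambda))\chi^2e^{2\lambda x}$ against the covariance measure of $M$ and $M^i$, again by \eqref{ints} and \eqref{small}. It is thus $\simeq\frac12F'(Z)\,d\la\bM,\bM^i\ra$.\qedhere
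\end{itemize}
\end{proof}

\paragraph{Step 3: proof of Proposition \ref{prop:decomp} in (C).} Choose $F(z)=z^{\gamma-1}$ on a neighbourhood of the range of $Z$ and $\hat R$, and define
\[
\Theta=\frac1\lambda\log\frac{\lambda Z}\fa,\qquad P^i=Z^{-\gamma}\big(\hat R^\gamma\hat\pi^i+\gamma\,\mathcal C^i\big).
\]
Then $\Theta-X$ and $P^i-\pi^i$ are $\oP$. By \eqref{reduced}, Lemma \ref{lem:WZ} and It\^o's formula,
\begin{align*}
d\Theta&\simeq\frac{d\bM}{\lambda Z}-\frac{d\la\bM\ra}{2\lambda Z^2},\\
dP^i&\simeq\frac\gamma Z\big(d\bM^i-P^id\bM\big)-\frac{\gamma(\gamma+1)}{2Z^2}\big(d\la\bM,\bM^i\ra-P^id\la\bM\ra\big).
\end{align*}
These formulas and \eqref{brC} show that $Z$ and $P^i$ are tight for the uniform topology on the time scale $T_N$. So, in an integral of a continuous function of $(Z,P)$ against a bracket, we may replace the bracket by the right side of \eqref{brC}, with an error $\oP$.

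The matrices $A_t$ have row sums equal to one, and $e^{\lambda X}=\lambda Z/\fa+\oP$. The replacement therefore reads
\[
d\la\bM^i,\bM^{i'}\ra\to A(i,i')\,\pi^i\,\frac{\lambda Z^2dt}{\fa^2T_N},\qquad d\la\bM,\bM^i\ra\to\pi^i\,\frac{\lambda Z^2dt}{\fa^2T_N},\qquad d\la\bM\ra\to\frac{\lambda Z^2dt}{\fa^2T_N}.
\]
The drift of $P^i$ and the bracket $\la\Theta,P^i\ra$ vanish. The process $\Theta$ has variance $1/(\lambda\fa^2)$ and drift $-1/(2\fa^2)$ per unit of rescaled time. The brackets of $P$ have the Wright--Fisher form, with rate $\gamma^2\lambda/\fa^2=1/(\lambda\fb^2)$. These are the constants in \eqref{constC}. \qed

\end{document}
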